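\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{introconjecture}{Conjecture}
\newtheorem*{introremark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\gm}{\mathbb G_m}
\newcommand{\Db}{\mathsf{D^b}}
\newcommand{\cl}{\mathcal}
\newcommand{\fr}{\mathfrak}
\newcommand{\git}{/\!/}
\newcommand{\sst}{{\mathrm{ss}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\MF}{MF}
\DeclareMathOperator{\Kos}{Kos}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Ind}{Ind}

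\begin{document}

\title{Derived categories of non-abelian GIT flips and flops}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Bondal--Orlov conjecture for flips and flops of smooth varieties that arise by varying the linearization of a reductive group action on a local complete intersection. The action is free on the two semistable loci, and nothing is assumed about stabilizers or weights on the wall. We also show that every smooth projective variety which is a free GIT quotient of a representation has a full exceptional collection. Both results come from a family of semi-orthogonal decompositions of a window category, parametrized by the complexified stability parameter. We construct the family for a maximal torus using vanishing cycles, and pass to the group through Verma modules.
\end{abstract}

\keywords{Derived categories, birational geometry, geometric invariant theory, representation theory}
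\maketitle

\section*{Introduction}

The minimal model program simplifies a variety one step at a time, and the derived category is expected to record each step. A flip should make the category smaller, and a flop should leave it unchanged. The prediction is due to Bondal and Orlov \cite{BO}, and Bridgeland proved it for threefold flops \cite{Bri}.

\begin{introconjecture}[Bondal--Orlov]
Let $Z_-\dashrightarrow Z_+$ be a flip of smooth complex varieties. Then $\Db(Z_+)$ embeds fully faithfully in $\Db(Z_-)$. For a flop, the two categories are equivalent.
\end{introconjecture}

In higher dimension, the most productive approach has been to write $Z_\pm$ as two GIT quotients of one variety. One then looks for a ``window'' in the equivariant derived category which restricts well to both sides. This idea was developed by Segal \cite{Seg}, Halpern-Leistner \cite{HL} and Ballard--Favero--Katzarkov \cite{BFK}, following work of Herbst, Hori and Page. It settles wall crossings that are governed by a single one-parameter subgroup.

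Walls with larger stabilizers have needed additional symmetry. The first example is the Grassmann flop \cite{DS,BLV}. For it, Ballard, Chidambaram, Favero, McFaddin and Vandermolen \cite{BCFMV} recover the window from a monoid compactification of the group, as part of a program to find windows for all reductive groups. Halpern-Leistner and Sam \cite{HLS}, building on \cite{SV}, treat quasi-symmetric representations, and \cite{HL2} treats stacks with self-dual cotangent complex. Semi-orthogonal decompositions of stacks are developed further in \cite{BPT}, and brane transport in non-abelian models is studied physically in \cite{EHKR}. For a general representation, however, the usual polytope of weights is too small to generate.

Our main result needs no symmetry. Let a reductive group $G$ act on an irreducible variety $X$, with a good quotient $X\to S$ where $S$ is quasi-projective. Let $L$ be a linearized line bundle, and let $X^\pm$ be the semistable loci of $L^{\pm1}$ relative to $S$. In a variation of GIT, $X$ is the semistable locus on the wall and $L$ points across the wall.

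\begin{introtheorem}\label{thm:main}
Assume that $X$ is a local complete intersection (for example, smooth), that $X^+$ and $X^-$ are smooth and non-empty, and that $G$ acts freely on both. Put $Z_\pm=X^\pm/G$.
\begin{enumerate}
\item If $K_{Z_+}$ is nef over $S$, there is an $S$-linear fully faithful functor $\Db(Z_+)\to\Db(Z_-)$.
\item If $K_{Z_+}$ and $K_{Z_-}$ are both nef over $S$, then $\Db(Z_+)\cong\Db(Z_-)$.
\end{enumerate}
In particular, the conjecture holds for every flip and flop of this form.
\end{introtheorem}

The method also applies when the quotient is projective. Grassmannians \cite{Kap} and smooth projective toric varieties \cite{Kaw} have full exceptional collections. Halpern-Leistner and Kemboi \cite{HLK} regard these as linear GIT quotients, and construct collections of vector bundles for groups of rank two near the anticanonical linearization. If complexes are allowed, there is no restriction on the group or on the linearization.

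\begin{introtheorem}\label{thm:fec}
Let $V$ be a representation of a connected reductive group $G$ with $\C[V]^G=\C$. Let $\chi$ be a character such that $G$ acts freely on $V^\sst(\chi)$. Then $V^\sst(\chi)/G$ has a full exceptional collection.
\end{introtheorem}

Instead of looking for a window for $V$, we enlarge $V$ to a self-dual representation $R$ and decompose the graded window of $R$. To a complexified stability parameter $t$ we attach a set $\Sigma_t\subset\C$ of critical values. For imaginary $t$, these values label the standard generators of the window. As $t$ moves we mutate the generators accordingly, and as $t$ tends to infinity a GIT quotient of $V$ splits off. The main point is that this procedure is consistent.

\begin{introtheorem}[Theorem~\ref{thm:family}]\label{thm:intro3}
The decomposition obtained in this way depends only on the homotopy class of the path of $t$ in the complement of an explicit hyperplane arrangement. On the appropriate semistable locus, moving $t$ by a period tensors the decomposition with the corresponding character.
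\end{introtheorem}

The set $\Sigma_t$ consists of the critical values of the effective twisted superpotential \cite{NS,HR}, or equivalently of the Hori--Vafa mirror \cite{HV}. That semi-orthogonal decompositions should follow such values is a well-known expectation, going back to Dubrovin and Kontsevich; see \cite{BDFKK,Iri,HL3}. For a torus we deduce Theorem~\ref{thm:intro3} from Seidel's Picard--Lefschetz theory.

The passage to $G$ is the new step. We replace irreducible representations by Verma modules, so that the window can be translated by any weight. Deep in the dominant chamber, the window is a small deformation of the abelian one and inherits its consistency. Translating the window only conjugates the relevant group of braids, so consistency holds everywhere.

\begin{introremark}
We do not prove the conjecture in full. Every flop is a variation of GIT for $\gm$, but on a variety that need not be a local complete intersection. We do not treat orbifold quotients. Our functors are composed of mutations, and we do not describe their kernels. Finally, nefness in Theorem~\ref{thm:main} is a stronger hypothesis than a $K$-inequality, which does not imply an embedding for general birational varieties \cite{ZZ}.
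\end{introremark}

\section{Notation and Conventions}

\subsection{Categories}
We work over $\C$. Triangulated categories carry their natural enhancements, and subcategories are thick. In a semi-orthogonal decomposition $\langle\cl A,\cl B\rangle$ we have $\Hom(\cl B,\cl A)=0$. The grading shift $\langle n\rangle$ is normalized by $\Hom(A,A\langle n\rangle)=A_n$.

A subcategory is linear over a quasi-projective base if and only if it is stable under the powers of an ample line bundle on that base. Linear decompositions restrict to open subsets of the base, and their mutations are linear \cite{Kuz}. If $P$ is a quasi-projective variety, a $P$-linear subcategory of $\Perf(P)$ with full support is all of $\Perf(P)$ \cite{Tho}.

For a connected reductive group $G$, fix a maximal torus $T$ and a Borel subalgebra $\fr b=\fr t\oplus\fr n$. Let $M$ be the character lattice, $W$ the Weyl group and $\rho$ the half sum of positive roots. Put $\fr z=(\fr t^*)^W$. A \emph{section} of a character $\xi$ is an invariant section of $\cl O\otimes\xi$. The $\xi$-semistable locus is the set where some section of a positive power of $\xi$ does not vanish.

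\subsection{Transport}
A \emph{configuration} is a finite union $\Sigma\subset\C$ of cosets of $2\pi i\Z$. We order it from top to bottom, and from left to right along each horizontal line. A \emph{periodic decomposition} over $\Sigma$ is a semi-orthogonal decomposition $\langle\cl C_u\rangle_{u\in\Sigma}$ with $\cl C_{u-2\pi i}=\cl C_u\langle1\rangle$, in which each piece is generated by a finite, possibly empty, exceptional collection. If each piece is generated by one object, we speak of a \emph{periodic collection} and consider its objects up to shift.

Suppose that $\Sigma$ moves without collisions. Whenever two adjacent points exchange their order, we keep the piece of the point on the right and mutate the piece of the point on the left through it. We call this \emph{transport}. By the braid relations \cite{BK}, it depends only on the homotopy class of the motion. Two properties follow directly from the rule.
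\begin{itemize}
\item[(T1)] If the points stay in disjoint small discs, then merging the pieces in each disc commutes with transport.
\item[(T2)] Suppose that the points form two periodic groups, one of which stays to the right of the other. Then the subcategory $\cl U$ generated by the right group is constant, and its decomposition is transported by the right group alone. The pieces of the left group embed in the Verdier quotient by $\cl U$. They form a periodic decomposition of it, which is transported by the left group alone.
\end{itemize}
When necessary, we shear the plane slightly in the vertical direction so that separate discs have separate heights.

\section{The critical values}

In Sections 2--4, $G$ is connected and $R$ is a representation of $G$. The ring $A=\C[R]$ is graded so that the linear functions have positive degrees and form a self-dual representation in each degree. Choose coordinates $x_1,\dots,x_N$, where $x_j$ has weight $-\beta_j$ and degree $m_j\ge1$. Choose an involution $j\mapsto j^*$ with $\beta_{j^*}=-\beta_j$ and $m_{j^*}=m_j$. We write $Qk=\sum k_j\beta_j$, and we assume that
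\begin{equation}\label{eq:onto}
\Z^N\to M\oplus\Z,\qquad k\mapsto(Qk,\ m\cdot k)
\end{equation}
is surjective. Let $D$ be its kernel.

\subsection{The Bethe equations}

\begin{defn}
For $t\in\fr t^*$, let $\Sigma_t$ be the set of numbers $u=-\sum m_jy_j$, where $(y,\sigma)\in\C^N\times\fr t$ solves
\begin{equation}\label{eq:bethe}
e^{y_j}=z_j:=m_j+\beta_j(\sigma),\qquad Qy=-t.
\end{equation}
\end{defn}

By \eqref{eq:onto}, $\Sigma_t$ is invariant under $2\pi i\Z$ and depends only on $t$ modulo $2\pi iM$.

Call a primitive cocharacter $\lambda$ a \emph{normal} if $\lambda^\perp$ is spanned by weights $\beta_j$. Put
\[
J_\lambda=\{j:\beta_j(\lambda)>0\},\qquad \beta_\lambda=\sum_{j\in J_\lambda}\beta_j,\qquad m_\lambda=\sum_{j\in J_\lambda}m_j .
\]
The \emph{walls} with normal $\lambda$ are the hyperplanes on which $t(\lambda)$ is a fixed element of $\pi i\beta_\lambda(\lambda)+2\pi i\Z$. Let $\cl H$ be the union of all walls. Put $\fr a=2\pi i\rho+\fr z$. Let $\cl H'$ be the union of the walls that do not contain $\fr a$, and put $B=\fr a\setminus\cl H'$.

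\begin{lem}\label{lem:bounds}
Consider a sequence of solutions of \eqref{eq:bethe}.
\begin{enumerate}
\item If $t$ is bounded, the $|z_j|$ are bounded away from zero.
\item If $t$ stays at a positive distance from $\cl H$, then $\sigma$ is bounded. This remains true if \eqref{eq:bethe} only holds up to $o(1)$.
\item If $t\in\fr a$ stays at a positive distance from $\cl H'$, then $\sigma$ is bounded.
\end{enumerate}
\end{lem}

\begin{proof}
Pass to a subsequence on which $\beta_j(\sigma)$ is bounded for $j\in F$ and tends to infinity for $j\notin F$. Let $\fr t_F$ be the annihilator of the weights in $F$. It is spanned by normals. Write $\sigma=\sigma'+\sigma''$ with $\sigma'$ bounded and $\sigma''\in\fr t_F$.

For $j\notin F$ we have $y_j-y_{j^*}\equiv\pi i+\delta_j$ modulo $2\pi i$, where $\delta_j\sim2m_j/\beta_j(\sigma)$. Hence
\begin{equation}\label{eq:sign}
-(\re t)(\re\sigma')=\tfrac12\sum_{j\in F}\re\beta_j(\sigma)\,\log|z_j/z_{j^*}|+o(1).
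\end{equation}
Each term of the sum is non-negative, and the $j$-th term is unbounded if $z_j\to0$. This proves (1).

If $\sigma$ is unbounded, then $\fr t_F\ne0$. For each normal $\lambda\in\fr t_F$ we have
\[
-t(\lambda)\equiv\pi i\beta_\lambda(\lambda)+\tfrac12\sum_{j\notin F}\beta_j(\lambda)\delta_j\pmod{2\pi i},
\]
so $t$ approaches the walls with normal $\lambda$. This proves (2). In case (3), one of these walls must contain $\fr a$. Therefore $\sum_{j\notin F}\beta_j(\lambda)\delta_j$ eventually vanishes for all normals in $\fr t_F$, and hence for all $\lambda\in\fr t_F$. But for $\lambda=\sigma''$ it tends to $\sum_{j\notin F}2m_j>0$.
\end{proof}

The map $\sigma\mapsto\prod z_j^{\beta_j}=e^{-t}$ is a morphism of smooth affine varieties of equal dimension, and $e^{-u}=\prod z_j^{m_j}$. By the lemma, this map is finite and flat over the complement of $\cl H$, and also over $B$. Let $\Omega$ be the set of $t\notin\cl H$ for which the solutions $\sigma$ are non-degenerate and give distinct values $e^{-u}$. Let $B^\circ\subset B$ be the set on which the number of distinct values $e^{-u}$ is largest. Modulo $2\pi iM$, both sets are Zariski open.

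The space $\fr a$ may lie inside a wall. In that case, as $t'\in\Omega$ tends to $t\in B$, some points of $\Sigma_{t'}$ converge to $\Sigma_t$. The others have $\sigma\to\infty$, and so $\re u\to-\infty$ by Lemma~\ref{lem:bounds}(1).

\subsection{The real locus}
For $\theta\in M_\R$ put $t_\theta=-2\pi i\theta$. We call these points \emph{real}. Let $\nabla=\sum_j[-\frac14,\frac14]\beta_j$, with interior $\nabla^\circ$. The point $t_\theta$ lies on a wall exactly when the affine span of some facet of $\theta+\nabla$ meets $M$.

\begin{lem}\label{lem:real}
There is a strictly convex $W$-invariant function $\psi$ on $\nabla^\circ$ such that
\[
\Sigma_{t_\theta}=\{-\psi(q-\theta)-2\pi in\ :\ q\in M\cap(\theta+\nabla^\circ),\ n\in\Z\}.
\]
All solutions over $t_\theta$ are non-degenerate. For general $\theta$ we have $t_\theta\in\Omega$.
\end{lem}

\begin{proof}
Pairing $\re t=0$ with $\re\sigma$, as in \eqref{eq:sign}, forces $\sigma=i\tau$ with $\tau$ real. Write $y_j=\log z_j+2\pi ik_j$ using the principal branch, and put $(q,n)=(Qk,m\cdot k)$. The remaining equation is
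\[
\Phi(\tau):=\frac1{2\pi}\sum_j\beta_j\arctan\big(\beta_j(\tau)/m_j\big)=\theta-q.
\]
The map $\Phi$ is the gradient of a function with positive definite Hessian, and it is a diffeomorphism onto $\nabla^\circ$. The even function $\psi=\sum m_j\log|z_j|$ satisfies $d\psi=2\pi\langle d\Phi,\tau\rangle$. It is therefore strictly convex as a function of $\Phi$. In particular, $\psi(q-\theta)-\psi(q'-\theta)$ is not constant in $\theta$ when $q\neq q'$.
\end{proof}

We refer to the point in the lemma by its label $(q,n)$, and we call $n$ its \emph{level}.

\begin{lem}\label{lem:wall}
Let $t_{\theta_0}$ be a general real point of a wall with normal $\lambda$. Move $t$ along a small half circle around it, with $(\re t)(\lambda)>0$, in the direction of increasing $\theta(\lambda)$. Up to homotopy, the points with $q\in\theta_0+\nabla^\circ$ stay fixed. The other points lie to their left and move rigidly, with $(q,n)$ going to $(q+\beta_\lambda,n+m_\lambda)$.
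\end{lem}

\begin{proof}
The other points have $q$ in the relative interior of the facet of $\theta_0+\nabla$ on which $\lambda$ is smallest. Write $\sigma=\lambda/\varsigma+\sigma'$, with $\sigma'$ in a complement of $\lambda$. The equations extend holomorphically to $\varsigma=0$, where they become the equations for the weights in $\lambda^\perp$. Moreover
\[
x:=-(t-t_{\theta_0})(\lambda)=2m_\lambda\varsigma+O(\varsigma^2).
\]
By Lemma~\ref{lem:real} for those weights, $(\varsigma,\sigma')$ is a holomorphic function of $t$ for each $q$ in the facet. Thus $u=2m_\lambda\log x+c_q+O(x)$. By strict convexity, the numbers $\re c_q$ are distinct for general $\theta_0$.

Along the half circle, $\arg x$ goes from $-\pi/2$ to $-3\pi/2$. For $j\in J_\lambda$, the argument of $z_j$ goes from $\pi/2$ to $3\pi/2$, so $k_j$ increases by one. The other $k_j$ do not change.
\end{proof}

\section{The abelian case}

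For general $\theta$, place the graded $T$-equivariant module $A\otimes\C_q\langle n\rangle$ at the point $(q,n)$. This gives a periodic collection $\cl E_T(\theta)$. The goal of this section is the following.

\subsection{A family of functions}

\begin{thm}\label{thm:torus}
Transport along a loop in $\Omega$ which is contractible in $\fr t^*\setminus\cl H$ fixes $\cl E_T(\theta)$.
\end{thm}

Choose a Euclidean structure on $\fr t_\R$, and use it to identify $\fr t$ with $\fr t^*$. For $0\le a\le1$ and $b=1-a$, consider the entire function
\[
f_{a,t}=\sum_j(e^{y_j}-m_jy_j-m_j)-a\,(t+Qy)(\sigma)-\tfrac b2(\sigma,\sigma)+\sum_iv_i^2 .
\]
The extra variables $v_i$ allow us to make the dimension $d$ of the fibers as large as we like. The group $2\pi iD$ acts by translation in $y$ and preserves $f_{a,t}$. The critical values of $f_{1,t}$ form $\Sigma_t$. For $t\in\Omega$, the critical points over each value are non-degenerate and form one $D$-orbit.

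Call a value \emph{tame} if $|df|$ is bounded away from zero on the preimage of some neighborhood of it. Symplectic parallel transport, for the standard K\"ahler form, is defined along any path of tame values.

\begin{lem}\label{lem:tame}
\begin{enumerate}
\item Let $a=1$, and let $t$ vary in a compact set disjoint from $\cl H$. Any sequence on which $f$ is bounded and $df\to0$ has a subsequence converging modulo $D$.
\item Let $a<1$ and $t=t_\theta$. Every value $u$ that is not tame has $\re u\le0$ and $\im u\in2\pi\Z$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $f$ is bounded and $df\to0$. Then $v\to0$, and
\[
e^{y_j}=m_j+a\beta_j(\sigma)+o(1),\qquad a(t+Qy)+b\sigma=o(1).
\]
It follows that
\begin{equation}\label{eq:value}
f=-m\cdot y+\tfrac b2(\sigma,\sigma)+o(1+|\sigma|).
\end{equation}
In case (1), $\sigma$ is bounded by Lemma~\ref{lem:bounds}(2). So each $\re y_j$ is bounded above, and $m\cdot y$ and $Qy$ are bounded. Hence $y$ is bounded modulo $D$.

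In case (2), pair the real part of the second equation with $\re\sigma$. As in \eqref{eq:sign}, the first term contributes at least $-o(|\re\sigma|)$. So $\re\sigma\to0$, and therefore $\re y_j\geq -o(1)$. The real part of \eqref{eq:value} now bounds $\im\sigma$. In the limit $\sum m_j\arg e^{y_j}=0$ by self-duality, and the claim follows from \eqref{eq:value}.
\end{proof}

Fix $t=t_\theta$, and let $k\in\Z^N$ have $q=Qk\in\theta+\nabla^\circ$. The equation
\[
2\pi a\big(\Phi(a\tau)+q-\theta\big)+b\tau=0
\]
has a unique solution, which depends continuously on $a\in[0,1]$. It gives a non-degenerate critical point of $f_{a,t}$ whose value lies on the line $\im u=-2\pi\,m\cdot k$. Join this value to a base point $u_*\gg0$ by a path that first runs to the right, just above that line. By Lemma~\ref{lem:tame} we obtain a vanishing cycle $V_k\subset f_{a,t}^{-1}(u_*)$. It is a Lagrangian $d$-sphere, and it varies continuously with $a$.

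\subsection{The vanishing cycles}
The smooth fibers are Stein manifolds with trivial canonical bundle. Any finite set of spheres lies in the Liouville domain cut out by a large ball, and the maximum principle shows that their Fukaya category does not depend on the ball. We use the following facts from \cite{Sei}.
\begin{itemize}
\item The Fukaya category is invariant under deformation of the Liouville domain and Lagrangian isotopy of the spheres.
\item The monodromy around a non-degenerate critical point is the Dehn twist $\tau_V$ in its vanishing cycle \cite[\S16]{Sei}.
\item $\tau_V(V')$ is isomorphic to the cone of $HF^*(V,V')\otimes V\to V'$ \cite[Corollary 17.17]{Sei}.
\end{itemize}
We pass to the opposite category, so that Seidel's order of vanishing paths becomes our order from top to bottom.

Let $\cl P$ be the category of $\Z^N$-graded free $A$-modules $P_k$ of rank one, with $Qk\in\theta+\nabla^\circ$. Thus $\Hom(P_k,P_{k'})=\C x^{k'-k}$ if $k\le k'$ coordinatewise, and it is zero otherwise.

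\begin{lem}\label{lem:floer}
For suitable gradings, the Floer cohomology between any finite set of the $V_k$ is concentrated in degrees $0$ and $d$. Its degree zero part is the corresponding subcategory of $\cl P$.
\end{lem}

\begin{proof}
We may take $a=0$. Then $f$ is a sum of functions of one variable, $V_k$ is defined for every $k\in\Z^N$, and all critical values lie on a vertical line. We may use the rays from the critical values through $u_*$ as vanishing paths. The thimble over a ray of angle $\alpha$ is an unstable manifold for the gradient of $\re(e^{-i\alpha}f)$. It is therefore a product of plane curves. In the quadratic variables, these curves are lines through the origin.

After rescaling, each remaining factor is $g(y)=e^y-y$, with critical points $2\pi il$ for $l\in\Z$. The preimage of the half plane $\re g>1$ has one component in $\re y<0$, and one component in $\re y>0$ for each $l$. Each maps isomorphically onto the half plane. The curve $C_l^\alpha$ through $2\pi il$ has one branch in the first component and one in the $l$-th. Both branches are straight rays in the coordinate $g$. For $\alpha<\alpha'$, it follows that $C_l^\alpha$ meets $C_{l'}^{\alpha'}$ exactly when $l\le l'$. They then meet once, at an angle $\alpha'-\alpha$, or half of this if $l=l'$.

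Distinct thimbles over the same ray are disjoint. If $m\cdot k<m\cdot k'$, then $V_k$ and $V_{k'}$ meet in one transverse point when $k\le k'$, and are disjoint otherwise. Every crossing, in each factor and in the base, is a small rotation in the same direction. So the intersection point has degree $0$ as a morphism $V_k\to V_{k'}$, and degree $d$ in the other direction.

Let $k\le k'\le k''$ be distinct. In each factor, the three curves bound a unique holomorphic triangle, possibly constant, and it is regular. The product is the unique triangle bounded by the three thimbles. Its image under $f$ has boundary on three rays through $u_*$, so it is constant by the open mapping theorem. The triangle thus lies in the fiber. Its linearized operator is an extension of the operator in the fiber by that of a constant triangle in $\C$. The latter is invertible, so the triangle is regular in the fiber.

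Hence all compositions in degree zero are $\pm1$. The signs form a $2$-cocycle on the poset $\Z^N$. Its order complex is contractible, so they can be removed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Place the $D$-orbit of $P_k$ at the point $(Qk,m\cdot k)$. The objects in an orbit are mutually orthogonal, and only finitely many of them interact with a given complex. So transport makes sense in $\cl P$, and it commutes with forgetting the $\Z^N$-grading. It suffices to work there.

Transport along the loop produces complexes over $\cl P$, all lying in degrees $[-C,C]$ for some $C$. Choose $d\gg C$. By Lemma~\ref{lem:floer}, truncation gives a functor from $\cl P$ to the Fukaya category $\cl F$. For our complexes $E,E'$, this functor is bijective on morphisms of degree less than $d-2C-1$. If both are represented by spheres, Poincar\'e duality gives
\[
\Hom^*_{\cl F}(E,E')=\Hom^*_{\cl P}(E,E')\oplus\Hom^*_{\cl P}(E',E)^\vee[-d].
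\]
The second summand vanishes when $E$ precedes $E'$ in an exceptional collection. So Dehn twists of such pairs agree with mutations in $\cl P$.

Now let $t$ run through the loop, with $a=1$, and always use the vanishing paths that run to the right. The fibers $f_{1,t}^{-1}(u_*)$ are identified by parallel transport in $t$. This transport is complete, by Lemma~\ref{lem:tame}(1) and because $\partial_tf$ grows linearly. The vanishing cycles move by isotopy, except when a critical value crosses a path. At such a moment they undergo the Dehn twists in one $D$-orbit of disjoint spheres, of which only finitely many meet a given cycle. By induction, the vanishing cycles represent the transported complexes at every stage.

Parallel transport is also defined over a disc bounding the loop in $\fr t^*\setminus\cl H$. The final vanishing cycles are therefore isotopic to the initial ones. So each transported complex $E$ is isomorphic in $\cl F$ to $P_k[s]$, for some $k$ over the same point. There are no morphisms between $E$ and $P_k$ of degree below $-C$, so $|s|\le C$. The isomorphism and its inverse therefore come from $\cl P$.
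\end{proof}

\section{From the torus to the group}

\subsection{Verma modules}
Let $\cl D$ be the derived category of graded $A$-modules with a compatible $(\fr g,T)$-action. Let $\Delta(q)$ be the Verma module of highest weight $q\in M$, and put $\Delta_q=A\otimes\Delta(q)$. Then
\[
\RHom(\Delta_q\langle n\rangle,\Delta_{q'}\langle n'\rangle)=\RHom_{(\fr g,T)}\big(\Delta(q),A_{n'-n}\otimes\Delta(q')\big).
\]
Write $w\cdot q=w(q+\rho)-\rho$. Recall that $\RHom(\Delta(q),\Delta(q'))$ vanishes unless $q'$ is obtained from $q$ by a sequence of increasing dot reflections \cite[Theorem 6.11]{Hum}.

Call $\theta\in M_\R$ \emph{regular} if $\theta+\rho$ is regular, and \emph{dominant} if $\theta+\rho$ is also dominant. Let $\theta$ be regular, and let $q\neq q'$ be exchanged by a dot reflection $s$. Call $q'$ the \emph{near} one if it lies on the same side of the mirror as $\theta$. Then
\begin{equation}\label{eq:near}
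q'-\theta\ \text{ lies strictly between }\ q-\theta\ \text{ and }\ s(q-\theta).
\end{equation}
In particular, if $q\in\theta+\nabla^\circ$, then so is $q'$, and $\psi(q'-\theta)<\psi(q-\theta)$.

For general dominant $\theta$, it follows that placing $\Delta_q\langle n\rangle$ at the point $(q,n)$ gives a periodic collection $\cl E(\theta)$. Let $\cl W_\theta$ be the category it generates.

We need two standard functors. Let $\iota$ be the forgetful functor from $G$-equivariant modules to $\cl D$. Its right adjoint $\pi$ is the derived Zuckerman functor, computed by relative Lie algebra cohomology. Its left adjoint is a shift of $\pi$, and $\pi\iota F$ contains $F$ as a summand \cite[Chapter III]{KV}.

For a simple reflection $s$, define $\iota_s$ and $\pi_s$ in the same way from the corresponding Levi subgroup. The functor $\iota_s$ is spherical, and the cone $\mathsf T_s$ of $\iota_s\pi_s\to\mathrm{id}$ is an equivalence. On category $\cl O$ it is inverse to the derived twisting functor \cite{AS}. All these functors commute with tensoring by $G$-modules, so they act on $A$-modules. By the case of $\fr{sl}_2$,
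\begin{equation}\label{eq:twist}
\mathsf T_s\Delta_q\cong\Delta_{s\cdot q}\ \text{ if }s\cdot q\ge q,\qquad
\mathsf T_s\Delta_q\cong\Delta_{s\cdot q}\text{ modulo }\langle\Delta_q\rangle\ \text{ otherwise.}
\end{equation}

For a character $\xi$ of $G$, let $\cl D^{\rm us}_\xi\subset\cl D$ consist of the objects on which every homogeneous section of a positive power of $\xi$ acts nilpotently. This subcategory is preserved by $\mathsf T_s^{\pm1}$. The functor $\pi$ sends it to complexes that vanish on $R^\sst(\xi)$.

\subsection{Crossing the walls}
A \emph{near-real path} follows the real locus through dominant points, is pushed slightly into $\Omega$, and avoids each wall by a small half circle around a general point. It passes a wall \emph{on the side of $\xi$} if $(\re t)(\lambda)\,\xi(\lambda)>0$ on the half circle.

\begin{prop}\label{prop:cross}
For a near-real path from $t_\theta$ to $t_{\theta'}$, there is an equivalence $\cl W_\theta\cong\cl W_{\theta'}$ which takes the transport of $\cl E(\theta)$ to $\cl E(\theta')$. If the path passes every wall on the side of $\xi$, the equivalence commutes with the functors to $\cl D/\cl D^{\rm us}_\xi$.
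\end{prop}

\begin{proof}
Between walls, only points of the same level exchange their order. When they do, their values of $\psi$ agree, so their objects are orthogonal by \eqref{eq:near}. It remains to treat the half circle of Lemma~\ref{lem:wall}.

Let $\cl W$ be generated by the $\Delta_q\langle n\rangle$ with $q\in\theta_0+\nabla$, and let $\cl I$ be generated by those with $q\in\theta_0+\nabla^\circ$. All other weights lie in the relative interiors of the two facets $F_-$ and $F_+$ on which $\lambda$ is smallest and largest. Let $\cl W_\pm$ be generated by $\cl I$ and the weights of $F_\pm$. So $\cl W_-$ is the category before the crossing, and $\cl W_+$ is the category after it. We claim that there is a subcategory $\cl K\subset\cl W$ with the following properties.
\begin{enumerate}
\item[(i)] $\cl K\subset\cl D^{\rm us}_\xi$ whenever $\xi(\lambda)>0$.
\item[(ii)] Both $\cl W_\pm\to\cl W/\cl K$ are fully faithful.
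\item[(iii)] For $q\in F_-$, the objects $\Delta_q\langle n\rangle$ and $\Delta_{q+\beta_\lambda}\langle n+m_\lambda\rangle$ agree up to shift modulo $\cl K$ and $\cl I$.
\end{enumerate}
We prove this for all regular $\theta_0$.

First suppose that $\lambda$ is antidominant. The ideal $I=(x_j)_{j\in J_\lambda}$ is then stable under $\fr b$. Let $\cl K$ be generated by the grading shifts of
\[
K_q=\Ind_{\fr b}^{\fr g}\big(A/I\otimes\C_{q+\beta_\lambda}\big),\qquad q\in F_-\cap M .
\]
The Koszul resolution of $A/I$ builds $K_q$ from the objects $\Delta_{q+\sum_{j\in J}\beta_j}$ with $J\subset J_\lambda$. For proper non-empty $J$, these lie in $\cl I$. This gives (iii). If $\xi(\lambda)>0$, all sections of positive powers of $\xi$ lie in $I$, which gives (i).

The $\lambda$-weights of $A/I$, $\fr n^-$ and $\fr n^*$ are non-negative. Now $\RHom(\Delta_{q'},K_q\langle n\rangle)$ is a graded piece of $H^*(\fr n,K_q)_{q'}$. So it vanishes when $q'(\lambda)<(q+\beta_\lambda)(\lambda)$. Similarly, $\RHom(K_q\langle n\rangle,\Delta_{q'})$ is, up to shift, a graded piece of
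\[
H^*\big(\fr n,\ A/I\otimes\C_{\beta_\lambda}\otimes\Delta(q')\big)_{q+\beta_\lambda},
\]
which vanishes when $q'(\lambda)>q(\lambda)$. Thus $\cl W_-$ and $\cl W_+$ are orthogonal to $\cl K$ on opposite sides, and (ii) follows.

If $\lambda$ is not antidominant, choose a simple root $\alpha$ with $\alpha(\lambda)>0$, and let $s$ be its reflection. By \eqref{eq:twist}, one of $\mathsf T_s^{\pm1}$ takes $\Delta_{q'}$ to $\Delta_{s\cdot q'}$ for every near weight $q'$. The same functor takes $\Delta_q$ to $\Delta_{s\cdot q}$ modulo $\Delta_{s\cdot q'}$ for the partner $q$ of $q'$. If $q\in\theta_0+\nabla$, then $q'\in\theta_0+\nabla^\circ$, by \eqref{eq:near} and because $\alpha(\lambda)\neq0$. So this functor identifies the data for $(\theta_0,\lambda)$ with the data for $(s\cdot\theta_0,s\lambda)$. The claim follows by induction.

By (ii) and (iii), $\cl W_-\cong\cl W/\cl K\cong\cl W_+$. By Lemma~\ref{lem:wall}, transport fixes the objects in $\cl I$ and mutates the others through objects of $\cl I$ only. By (iii), each transported object agrees modulo $\cl I$ with the object of $\cl E(\theta')$ at the same point. The two also occupy the same position relative to the generators of $\cl I$. The functor to the quotient by $\cl I$ is fully faithful on objects with these orthogonality properties, so they are isomorphic up to shift.
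\end{proof}

\subsection{Translating the window}

\begin{thm}\label{thm:verma}
Let $\theta$ be general and dominant, and put $F_\theta=(t_\theta+\fr z)\setminus\cl H$. Transport along a loop in $F_\theta\cap\Omega$ which is contractible in $F_\theta$ fixes $\cl E(\theta)$.
\end{thm}

\begin{proof}
Write a bar for images in the torus $T^\vee=\fr t^*/2\pi iM$. Put
\[
\Gamma=\pi_1(\overline{F_\theta\cap\Omega}),\qquad\Gamma_0=\ker\big(\Gamma\to\pi_1(\overline{F_\theta})\big).
\]
We must show that $\Gamma_0$ fixes $\cl E(\theta)$. Both fundamental groups are finitely presented, and the map between them is surjective. By \cite{Sal}, the target is generated by near-real paths from $t_\theta$ to points $t_{\theta+\eta}$, where $\eta$ is a character of $G$. So there is a finite set $\Xi$ of normal generators of $\Gamma_0$ which, together with these paths, generates $\Gamma$.

Let $\mu\in M$ be a general regular dominant weight. The collections $\cl E(\theta+p\mu)$, for $p\ge0$, all lie over the same configuration. We first show that $\Gamma_0$ fixes $\cl E(\theta+p\mu)$ when $p\gg0$.

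The action of $\Xi$ involves only finitely many levels, up to periodicity. For $p\gg0$ and the finitely many relevant $l$, the module $A_l\otimes\Delta(p\mu+q')$ is a direct sum of Verma modules with dominant highest weights. Taking leading terms of intertwiners identifies
\[
\RHom\big(\Delta(p\mu+q),\ A_l\otimes\Delta(p\mu+q')\big)\cong(A_l)_{q-q'} .
\]
Composition is given by the fusion operator, followed by multiplication in $A$. The fusion operator is a rational function of $p$ which tends to the identity as $p\to\infty$ \cite[Propositions 2.3 and 3.2]{ES}.

These finite directed algebras thus form a family over the local ring of the point $1/p=0$, whose special fiber is the algebra of $\cl E_T(\theta)$. Mutations can be performed over this local ring. By Theorem~\ref{thm:torus}, each complex produced by an element of $\Xi$ reduces to a shift of the original object. By Nakayama's lemma, the same holds over the local ring, and hence for all large $p$. So $\Xi$ fixes $\cl E(\theta+p\mu)$.

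Consider the elements of $\Gamma$ that take $\cl E(\theta+p\mu)$ to its image under some autoequivalence. They form a subgroup, in which the elements fixing the collection are normal. This subgroup contains $\Xi$. It contains the near-real paths by Proposition~\ref{prop:cross}, because $\cl E(\theta+p\mu+\eta)=\cl E(\theta+p\mu)\otimes\eta$. So it is all of $\Gamma$, and $\Gamma_0$ fixes $\cl E(\theta+p\mu)$.

Finally, consider the projection $T^\vee\to T^\vee/\overline{\fr z}$. Over a Zariski open subset of the base, it is a topologically locally trivial fibration compatible with $\overline{\cl H}$ and $\overline\Omega$ \cite{Ver}. Since $\theta$ is general, $t_\theta$ lies over this subset. Choose a near-real path $\ell$ from $t_\theta$ to $t_{\theta+p\mu}$, and perturb it to lie over this subset too. It is a loop in $T^\vee$, and conjugation by it preserves the image of $\Gamma_0$ in $\pi_1(\overline\Omega)$. By Proposition~\ref{prop:cross}, it takes $\cl E(\theta)$ to a collection equivalent to $\cl E(\theta+p\mu)$. Hence $\Gamma_0$ fixes $\cl E(\theta)$.
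\end{proof}

\subsection{The family of decompositions}
Now let $\theta\in-\rho+\fr z_\R$ be general, so that $t_\theta\in B^\circ$. Let $L(q)$ be the irreducible representation of highest weight $q$. Consider the graded $G$-equivariant modules
\[
A\otimes L(q)\langle n\rangle,\qquad q\in\theta+\nabla^\circ\text{ dominant},\quad n\in\Z .
\]
They generate a category $\cl M_\theta$, which is the graded form of the window of \cite{SV,HLS}. For $u\in\Sigma_{t_\theta}$, let $\cl A_u$ be generated by those whose label $(q,n)$ gives the point $u$. Generators of the same level are orthogonal, so this is a periodic decomposition of $\cl M_\theta$. We call it \emph{standard}.

For every character $\xi$, the restriction of $\cl M_\theta$ to $R^\sst(\xi)$ is fully faithful. Indeed, for any dominant cocharacter $\lambda\neq0$, the weights of the generators lie in an open interval of length $\beta_\lambda(\lambda)-2\rho(\lambda)$. This length is the weight of the determinant of the conormal bundle of an unstable stratum of type $\lambda$. So the quantization theorem applies \cite[Theorem 3.29]{HL}, as in \cite[Theorem 3.2]{HLS}.

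\begin{thm}\label{thm:family}
\begin{enumerate}
\item Transport of the standard decomposition along a path in $B^\circ$ depends only on the homotopy class of the path in $B$.
\item Let $\xi,\eta$ be characters of $G$ such that $\xi(\lambda)=0$ implies $\eta(\lambda)=0$ for all normals $\lambda$. Transport along the class of the path
\[
t_\theta+s(1-s)\xi-2\pi is\eta,\qquad0\le s\le1,
\]
takes $\langle\cl A_u\rangle$ to a decomposition whose restriction to $R^\sst(\xi)$ is that of $\langle\cl A_u\otimes\eta\rangle$.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cl B_u\subset\cl D$ be generated by all $\Delta_q\langle n\rangle$ with $q\in\theta+\nabla^\circ$ whose label gives $u$. This set of weights is stable under the dot action. By the BGG resolution and by central characters,
\begin{equation}\label{eq:compat}
\iota\cl A_u\subset\cl B_u,\qquad\pi\cl B_u\subset\cl A_u .
\end{equation}
A mutated piece is an orthogonal complement, and $\pi$ is adjoint to $\iota$ on both sides up to shift. So \eqref{eq:compat} persists under transport. Since $\pi\iota F$ contains $F$, the transport of $\cl A_u$ is generated by $\pi$ of the transport of $\cl B_u$.

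Given a path in $B^\circ$, translate it by $-2\pi ic$, where $c$ is small and general and $\theta+c$ is dominant. Then perturb it into $F_{\theta+c}\cap\Omega$. The points of the new configuration either stay in small discs around the old points or stay far to the left. By (T1) and (T2), the transport of $\langle\cl B_u\rangle$ is obtained by merging objects in the transport of $\cl E(\theta+c)$.

A homotopy in $B$ translates to a homotopy in $F_{\theta+c}$, so (1) follows from Theorem~\ref{thm:verma}. The translate of the path in (2) is homotopic in $F_{\theta+c}$ to a near-real path that passes each wall on the side of $\xi$. By Theorem~\ref{thm:verma} and Proposition~\ref{prop:cross}, the transported pieces agree with $\cl B_u\otimes\eta$ modulo $\cl D^{\rm us}_\xi$. Now apply $\pi$.
\end{proof}

\section{Analyzing the limit}

Let $V$ be a representation of $G$ on which a central cocharacter $\nu$ acts with weight one. Put
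\[
R=V\oplus R_+,\qquad R_+=V^*\oplus\C\oplus E\oplus E^*,
\]
where $E$ is a faithful representation. Give the coordinates on $V$, $V^*$ and $\C$ degree one, and give those on $E\oplus E^*$ a large degree. Then \eqref{eq:onto} holds. We take $E$ large enough that $\cl M_\theta\neq0$.

Now change the grading by $\nu$, replacing $m_j$ with $m_j'=m_j-\beta_j(\nu)$. The coordinates on $V$ get degree zero, and those on $R_+$ get positive degree. We also replace $u$ with $-\sum m'_jy_j=u-t(\nu)$, which only translates each configuration. With these conventions, and with characters placed in degree zero, Theorem~\ref{thm:family} holds unchanged.

\subsection{Recovering the quotient}
For a character $\xi$, put
\[
\cl Y_\xi=[(V^\sst(\xi)\times R_+)/(G\times\gm)],
\]
where $\gm$ acts through the grading. Let $\cl N_\xi\subset\Db(\cl Y_\xi)$ be generated by the restriction of $\cl M_\theta$.

On the line $t_\theta+r\xi$, the numbers $e^{-u}$ are algebraic functions of $e^{-r}$. As $\re r\to\infty$, the points of the configuration therefore have expansions
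\[
u=hr+c+o(1),\qquad h\in\mathbb Q .
\]
The points with given $(h,c)$ form a \emph{cluster} of \emph{slope} $h$. Transport the standard decomposition along the positive real ray, perturbed into $B^\circ$, to $r\gg0$.

\begin{prop}\label{prop:limit}
\begin{enumerate}
\item All slopes are non-negative. If $\cl U$ is generated by the pieces of positive slope, then restriction induces an equivalence $\cl M_\theta/\cl U\cong\cl N_\xi$.
\item The clusters of slope zero give a periodic decomposition $\langle\cl L_c\rangle$ of $\cl N_\xi$, which is linear over $V\git_\xi G$.
\item Let $P\subset V\git_\xi G$ be a non-empty open set over which $G$ acts freely. There is a unique $c$ such that, over $P$, the piece $\cl L_c$ is the pullback of $\Db(P)$ in degree zero. All pieces other than its grading shifts vanish over $P$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:bounds}(3), the $z_j$ are bounded along the ray. So $\re u=-\sum m_j'\log|z_j|$ is bounded below, and $h\ge0$.

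View $\cl M_\theta$ inside the derived category of $R^\sst(\xi)$. By Theorem~\ref{thm:family}, transport from $r$ to $r-2\pi ip$ tensors every piece with $\xi^p$. During this motion, points of larger slope stay to the right of points of smaller slope. The clusters of slope $h$ move rigidly by $-2\pi iph$. Let $\cl U_h$ be generated by the pieces of slope at least $h$, and let $\cl L_{h,c}\subset\cl U_h/\cl U_{>h}$ be the piece of a cluster. By (T1) and (T2), each $\cl U_h$ is stable under $\xi^{\pm1}$, and
\begin{equation}\label{eq:drift}
\cl L_{h,c}=\cl L_{h,c}\otimes\xi^p\langle ph\rangle\qquad\text{whenever }ph\in\Z .
\end{equation}

Let $x\in V^\sst(\xi)\times\{0\}$. We show by descending induction on $h>0$ that the fiber of $\cl U_h$ at $x$ is zero. The fiber functor factors through $\cl U_h/\cl U_{>h}$. The set of degrees occurring in the fibers of $\cl L_{h,c}$ is finite, and by \eqref{eq:drift} it is invariant under translation by $ph\neq0$. So it is empty. By the graded Nakayama lemma, $\cl U$ vanishes on $\cl Y_\xi$.

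Choose finite sets $g$ and $g'$ of sections of a power of $\xi$, of degree zero and of positive degrees respectively. Choose them so that they have no common zero on $R^\sst(\xi)$, and so that $g$ cuts out the complement of $V^\sst(\xi)\times R_+$. Morphisms on this open set are computed by a colimit of Koszul complexes on powers of $g$. So restriction is fully faithful on the quotient of $\cl M_\theta$ by the objects $F'=\Kos(g)\otimes F$, with $F\in\cl M_\theta$.

It remains to show that $F'\in\cl U$. Suppose not, and let $\cl L_c$ be the last piece of $\cl M_\theta/\cl U$ in which $F'$ has a non-zero component. The other terms of $\Kos(g')\otimes F'$ are sums of objects $F'\otimes\xi^{j}\langle-l\rangle$ with $l>0$. By \eqref{eq:drift} with $h=0$, they have no component in $\cl L_c$. This contradicts $\Kos(g')\otimes F'=0$. We have proved (1), and (2) follows from \eqref{eq:drift}.

For (3), note that $\cl Y_\xi$ is a graded vector bundle over $P$. There $\cl N_\xi$ generates the whole derived category, since it contains a non-zero vector bundle and is stable under ample twists and grading shifts. By linearity, semi-orthogonality persists on the fiber $R_+$ over any $x\in P$.

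Let $F\in\cl L_c$ be non-zero on this fiber. Let $n_1\le n_2$ be the extreme shifts $\cl O\langle n\rangle$ in its minimal resolution. Then $\RHom(F_x\langle n_2-n_1\rangle,F_x)\neq0$, so $n_1=n_2$. Any two non-zero objects generated by the same $\cl O\langle n\rangle$ have morphisms in both directions. So at each $x$, exactly one piece is non-zero in degree zero. The loci in $P$ belonging to the different pieces are closed and disjoint, and only finitely many are non-empty. Since $P$ is connected, a single piece occurs. It consists of pullbacks from $P$, is linear, and has full support. So it is $\Db(P)$.
\end{proof}

\subsection{Exceptional collections}\label{sec:homog}
An arbitrary representation $V_1$ of $G$ can be put in the form above. Let $V=V_1\oplus\C$ and $\widehat G=G\times\gm$, where $\gm$ scales $V$. Let $\xi_0$ be the standard character of this $\gm$. Then $V\git_{\xi_0}\widehat G$ contains $V_1\git G$ as an open subset. Over that subset,
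\[
[V^\sst(\xi_0)/\widehat G]=[V_1/G],\qquad[V^\sst(k\xi_0+\chi)/\widehat G]=[V_1^\sst(\chi)/G]\quad\text{for }k\gg0 .
\]

\begin{proof}[Proof of Theorem~\ref{thm:fec}]
Let $V_1$ be the given representation. Since $\C[V_1]^G=\C$, the open subset above is everything. Apply Proposition~\ref{prop:limit}(3) to $\xi=k\xi_0+\chi$ and $P=V_1^\sst(\chi)/G$. It identifies $\Db(P)$ with a piece $\cl L_c$, and that piece is generated by an exceptional collection.
\end{proof}

\section{Flips and flops}

We keep the hypotheses of Theorem~\ref{thm:main}. Every point of the non-empty set $X^+\cap X^-$ has a closed orbit. Otherwise it would have a limit under a one-parameter subgroup acting trivially on the fiber of $L$, and this limit would be a semistable point with non-trivial stabilizer. Hence $Z_\pm\to S$ are projective and birational. Until Section~\ref{sec:glue} we assume that $S$, and hence $X$, is affine.

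\subsection{A linear model}

\begin{lem}\label{lem:model}
After changing the presentation of the stack $[X/G]$, we may assume the following. The group $G$ is connected, and $L$ is a character $\chi$. There are representations $V_0$ and $U\neq0$, an invariant $g\in\C[V_0]^G$, and an equivariant map $e\colon V_0\to U$, such that $e$ is a regular section on $\{g\neq0\}$ with zero scheme $X$.
\end{lem}

\begin{proof}
Inducing to a general linear group makes $G$ connected. Embed $X$ equivariantly in a representation. Replace $X$ by the product over $X$ of the frame bundles of $L$ and of the normal bundle, and enlarge $G$ accordingly. Now $L$ is a character, and the equivariant $K$-theory class of the cotangent complex comes from a virtual representation. The same is then true of the conormal bundle $I/I^2$ for any new equivariant embedding in a representation.

Since $X$ is affine and $G$ is reductive, exact sequences of equivariant vector bundles split, and every such bundle is a summand of one coming from a representation. So $I/I^2\oplus(U_1\otimes\cl O)\cong U^*\otimes\cl O$ for some representations $U_1$ and $U\neq0$. Add $U_1^*$ to the ambient representation, and call the result $V_0$. The conormal bundle becomes $U^*\otimes\cl O$. Lift its generators equivariantly to the ideal of $X$ to obtain $e$. Then $X$ is open and closed in the zero scheme of $e$, and an invariant function separates it from the rest.
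\end{proof}

Put $V_1=V_0\oplus U^*$, and let $w(v,\phi)=\phi(e(v))$. Let $S_1$ be the open set $\{g\ne0\}$ in $V_1\git G$. Consider the points of $V_0$ with $g\neq0$ which are stable with trivial stabilizer, for the characters $0$, $\chi$ and $-\chi$ respectively. Multiply each of these three sets by $U^*$, and let $P_0$, $P_+$ and $P_-$ be the quotients by $G$. Each is an open subset of the corresponding GIT quotient of $V_1$, and $\varnothing\neq P_0\subset P_\pm$. Since $X^\pm$ is smooth, the critical locus of $w$ on $P_\pm$ is $Z_\pm$. This locus is closed in the whole quotient over $S_1$.

\subsection{The affine case}
We apply Section 5 to $V=V_1\oplus\C$ and $\widehat G$, as in Section~\ref{sec:homog}. Put $\xi_\pm=k\xi_0\pm\chi$ with $k\gg0$.

\subsubsection*{Step 1: two equivalent pieces}
Consider the plane $t=t_\theta+r\xi_0+s\chi$. As $\re r\to\infty$, the points have the form $hr+c(s)+o(1)$, where $e^{-c(s)}$ is algebraic in $e^{-s}$. Outside a set of $s$ that is finite modulo $2\pi i$, this expansion is locally uniform and distinct clusters stay distinct. After moving $\theta$ in the direction of $\chi$, we may assume that this set contains no real number.

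The affine space $t_\theta+\fr z_\R$ lies in $B$. So by Theorem~\ref{thm:family}(1), all transports near this space are compatible. By Proposition~\ref{prop:limit}, (T1) and (T2), the clusters with $h=0$ give a periodic decomposition $\langle\cl C_i(s)\rangle$ of $\cl N_{\xi_0}$ for each real $s$. These decompositions are related by transport. They are linear over $V\git_{\xi_0}\widehat G$, because this holds at $s=0$.

At $s=0$, one piece $\cl C_0$ equals $\Db(P_0)$ over $P_0$, and all pieces other than its grading shifts vanish there. A point never crosses its own translates, so this remains true for all $s$. Fix $s_0\gg0$, and put $\cl C_i^\pm=\cl C_i(\pm s_0)$. The mutation functors give a linear equivalence
\begin{equation}\label{eq:equiv}
\cl C_0^+\cong\cl C_0^- .
\end{equation}

We next compare these pieces with the limits along $\xi_\pm$. We treat the sign $+$, the other being symmetric. Take the polynomial whose roots are the distinct numbers $e^{-u}$. For $k_0$ large, its coefficients and discriminant are monomials times units in the coordinates $e^{-s}$ and $e^{-(r-k_0s)}$, near their origin. By the Abhyankar--Jung theorem, the roots and their differences are fractional monomials times units there. So
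\[
u=hr+h's+c+o(1)
\]
uniformly in this region. The region contains both the points $(r,s_0)$ with $r\gg0$ and the far part of the ray $\xi_+$. Since $k$ is large, the slope $kh+h'$ vanishes only if $h=h'=0$.

Apply Proposition~\ref{prop:limit} to $\xi_+$, together with (T1) and (T2). The pieces $\cl C_i^+$ with $h'\neq0$ vanish on $\cl Y_{\xi_+}$, and the others embed in $\cl N_{\xi_+}$. Those with a given limit $c$ form a semi-orthogonal decomposition of $\cl L_c$. Let $\cl L^\pm$ be the piece of $\cl N_{\xi_\pm}$ that equals $\Db(P_\pm)$ over $P_\pm$. Restricting to $P_0$ shows that $\cl C_0^\pm\subset\cl L^\pm$.

From now on we restrict all categories to $S_1$.

\subsubsection*{Step 2: imposing the equations}
Let $H=\gm$ scale $U^*$, and extend this action to $R$. The generators of $\cl M_\theta$ are $H$-equivariant, and mutation preserves equivariance. So the decompositions above and the equivalence \eqref{eq:equiv} lift to $H$-equivariant categories.

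For a smooth stack $\cl Y$ with the function $w$, let $\MF(\cl Y)$ be the idempotent-completed $H$-equivariant singularity category of $w^{-1}(0)$. It is obtained by taking $\C[w]/(w)$-modules in $\Db(\cl Y)$ and inverting the natural operator of degree two \cite{Pre}. This construction applies to any $H$-equivariant $\C[w]$-linear category. It preserves linear equivalences, fully faithful functors and semi-orthogonal decompositions.

Objects of $\MF(\cl Y_{\xi_\pm})$ are supported on the critical locus of $w$. The part of that locus over $P_\pm$ is open and closed in it. So we have an orthogonal splitting
\[
\MF(\cl L^\pm)=\cl T_\pm\oplus\cl J_\pm ,
\]
where $\cl J_\pm$ vanishes over $P_\pm$, and $\cl T_\pm$ embeds in $\MF(P_\pm)$ by restriction. By \cite{Isi,Shi}, $\MF(P_\pm)\cong\Db(Z_\pm)$. The subcategory $\cl T_\pm$ is stable under $L$. It has full support, because it contains the images of the objects $F\otimes\cl O_{Z_\pm}$ for $F\in\cl L^\pm$. Hence $\cl T_\pm=\Db(Z_\pm)$.

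The pieces $\cl C_i^\pm\subset\cl L^\pm$ now induce a decomposition $\Db(Z_\pm)=\langle\cl D_i^\pm\rangle$, in which only $\cl D_0^\pm$ has full support. From \eqref{eq:equiv} we get an equivalence
\begin{equation}\label{eq:equiv2}
\cl D_0^+\oplus\cl J_0^+\cong\cl D_0^-\oplus\cl J_0^-,
\end{equation}
with $\cl J_0^\pm\subset\cl J_\pm$. It is linear over $\C[V_0]^G_g$. The categories $\cl J_0^\pm$ vanish over the generic point of $S$.

\subsubsection*{Step 3: the canonical bundle}
We claim that $\cl D_0^+=\Db(Z_+)$ if $\omega=\omega_{Z_+}$ is nef over $S$.

Suppose that some other $\cl D_i^+$ is non-zero. For each such piece we have
\[
c_i(s)-c_0(s)=(C_i+o(1))e^{-\kappa_is},\qquad C_i\neq0,\quad\kappa_i\in\mathbb Q_{>0}.
\]
Let $\kappa$ be the smallest of the $\kappa_i$. Let $\cl I$ be generated by $\cl D_0^+$ and the pieces with $\kappa_i>\kappa$. Then $\cl I\neq\Db(Z_+)$.

Move $s$ from $s_0$ to $s_0-2\pi ip$, with $p>0$ sufficiently divisible. By Theorem~\ref{thm:family} with $\xi=\xi_+$ and $\eta=p\chi$, transport takes $\cl I$ to $\cl I\otimes L^p$.

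On the other hand, the configuration turns $\kappa p$ times counterclockwise around the small disc containing the points of $\cl I$. When the first piece of a decomposition of $\Db(Z_+)$ moves to the last position by passing on the left, it is mutated through all the others. By Grothendieck duality over $S$, this tensors it with $\omega^{-1}$. So a full counterclockwise turn tensors every piece with $\omega^{-1}$, and
\[
\cl I\otimes L^p=\cl I\otimes\omega^{-\kappa p}.
\]
Thus $\cl I$ is stable under $L^p\otimes\omega^{\kappa p}$, which is ample. Since $\cl I$ has full support, it is all of $\Db(Z_+)$. This contradiction proves the claim.

\subsubsection*{Step 4: conclusion}
The variety $Z_+$ is connected, so $\Db(Z_+)$ has no non-trivial orthogonal splitting. It therefore lies in one summand on the right of \eqref{eq:equiv2}. By its support, that summand is $\cl D_0^-$. We obtain a fully faithful functor $\Db(Z_+)\to\Db(Z_-)$. If $K_{Z_-}$ is also nef, then $\cl D_0^-=\Db(Z_-)$ by Step 3, and the functor is an equivalence.

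The functor is linear over $\C[V_0]^G_g$, which surjects onto $\cl O(S)$. Its image is $S$-linear because $S$ is affine. The Hochschild cohomology of $Z_+$ vanishes in negative degrees, so an $S$-linear structure on $\Db(Z_+)$ is determined by the ring map $\cl O(S)\to HH^0(Z_+)$. Hence the functor is $S$-linear. This proves Theorem~\ref{thm:main} for affine $S$.

\subsection{Gluing}\label{sec:glue}
For quasi-projective $S$, choose a torsor $S'\to S$ under a vector bundle with $S'$ affine \cite{Jou}. The hypotheses of Theorem~\ref{thm:main} survive base change to $S'$. Put $Z'_\pm=Z_\pm\times_SS'$. The affine case gives an $S'$-linear fully faithful functor $\Phi'\colon\Db(Z'_+)\to\Db(Z'_-)$ with admissible image. The following lemma completes the proof of Theorem~\ref{thm:main}.

\begin{lem}
The functor $\Phi'$ is the base change of an $S$-linear functor $\Phi$. This functor is fully faithful, and it is an equivalence if $\Phi'$ is.
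\end{lem}

\begin{proof}
Linear functors are given by coherent kernels on the derived fiber product \cite{BNP}. First assume that $S$ is affine and $S'=S\times\mathbb A^n$. For $a\in\mathbb A^n$, let $\Phi_a$ be the restriction of $\Phi'$ to $S\times\{a\}$. Let $\Psi_a$ be the base change of $\Phi_a$ to $S'$, with right adjoint $\Psi_a^!$.

Over $S\times\{a\}$, the counit $\Psi_a\Psi_a^!\Phi'\to\Phi'$ is an isomorphism, and $\Psi_a^!\Phi'$ is the identity. By properness, there is an open neighborhood $U_a$ of $S\times\{a\}$ over which the counit is an isomorphism and $\Psi_a^!\Phi'$ takes points to points. Since $Z_+\to S$ is birational, $\Psi_a^!\Phi'$ is then given by a line bundle. This line bundle extends to $Z_+\times\mathbb A^n$ and is trivial on $Z_+\times\{a\}$, so it is trivial. Thus $\Phi'\cong\Psi_a$ over $U_a$.

For each $x\in S$, the sets $U_a$ and $U_0$ meet in $\{x\}\times\mathbb A^n$. So $\Phi_a\cong\Phi_0$ near $x$. Hence the argument above applies to $\Psi_0$ over all of $S'$, and $\Phi'\cong\Psi_0$.

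In general, we obtain functors on the members of an affine cover of $S$, whose base changes are identified with $\Phi'$. By full faithfulness, their kernels have no negative self-extensions, and their automorphisms are the units on $Z_+$. Units are constant along the fibers of $Z'_+\to Z_+$. So the isomorphisms on overlaps descend and satisfy the cocycle condition, and the kernels glue. Being fully faithful, or an equivalence, is local on $S$.
\end{proof}

\begin{thebibliography}{BDFKK}

\bibitem[AS03]{AS} H. H. Andersen and C. Stroppel. Twisting functors on $\cl O$. \emph{Represent. Theory} 7 (2003), 681--699.

\bibitem[BCFMV21]{BCFMV} M. R. Ballard, N. K. Chidambaram, D. Favero, P. K. McFaddin, and R. R. Vandermolen. Kernels for Grassmann flops. \emph{J. Math. Pures Appl.} 147 (2021), 29--59.

\bibitem[BDFKK13]{BDFKK} M. Ballard, C. Diemer, D. Favero, L. Katzarkov, and G. Kerr. The Mori program and non-Fano toric homological mirror symmetry. arXiv:1302.0803.

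\bibitem[BFK19]{BFK} M. Ballard, D. Favero, and L. Katzarkov. Variation of geometric invariant theory quotients and derived categories. \emph{J. Reine Angew. Math.} 746 (2019), 235--303.

\bibitem[BK90]{BK} A. Bondal and M. Kapranov. Representable functors, Serre functors, and mutations. \emph{Math. USSR Izv.} 35 (1990), 519--541.

\bibitem[BLV16]{BLV} R.-O. Buchweitz, G. Leuschke, and M. Van den Bergh. Non-commutative desingularization of determinantal varieties, II. \emph{Int. Math. Res. Not.} (2016), 2748--2812.

\bibitem[BNP17]{BNP} D. Ben-Zvi, D. Nadler, and A. Preygel. Integral transforms for coherent sheaves. \emph{J. Eur. Math. Soc.} 19 (2017), 3763--3812.

\bibitem[BO02]{BO} A. Bondal and D. Orlov. Derived categories of coherent sheaves. In \emph{Proc. ICM, Vol. II (Beijing, 2002)}, 47--56.

\bibitem[BPT26]{BPT} C. Bu, T. P\u{a}durariu, and Y. Toda. Semiorthogonal decompositions for stacks. arXiv:2605.25976.

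\bibitem[Bri02]{Bri} T. Bridgeland. Flops and derived categories. \emph{Invent. Math.} 147 (2002), 613--632.

\bibitem[DS14]{DS} W. Donovan and E. Segal. Window shifts, flop equivalences and Grassmannian twists. \emph{Compos. Math.} 150 (2014), 942--978.

\bibitem[EHKR26]{EHKR} R. Eager, K. Hori, J. Knapp, and M. Romo. Grade restriction rule for D-brane transport in non-abelian gauged linear sigma models. arXiv:2611.24250.

\bibitem[ES99]{ES} P. Etingof and O. Schiffmann. Lectures on the dynamical Yang--Baxter equations. arXiv:math/9908064.

\bibitem[HL15]{HL} D. Halpern-Leistner. The derived category of a GIT quotient. \emph{J. Amer. Math. Soc.} 28 (2015), 871--912.

\bibitem[HL20]{HL2} D. Halpern-Leistner. Derived $\Theta$-stratifications and the $D$-equivalence conjecture. arXiv:2010.01127.

\bibitem[HL23]{HL3} D. Halpern-Leistner. The noncommutative minimal model program. arXiv:2301.13168.

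\bibitem[HLK22]{HLK} D. Halpern-Leistner and K. Kemboi. Full exceptional collections of vector bundles on rank-two linear GIT quotients. arXiv:2202.12876.

\bibitem[HLS20]{HLS} D. Halpern-Leistner and S. Sam. Combinatorial constructions of derived equivalences. \emph{J. Amer. Math. Soc.} 33 (2020), 735--773.

\bibitem[HR13]{HR} K. Hori and M. Romo. Exact results in two-dimensional $(2,2)$ supersymmetric gauge theories with boundary. arXiv:1308.2438.

\bibitem[HV00]{HV} K. Hori and C. Vafa. Mirror symmetry. arXiv:hep-th/0002222.

\bibitem[Hum08]{Hum} J. E. Humphreys. \emph{Representations of Semisimple Lie Algebras in the BGG Category $\cl O$}. Amer. Math. Soc., 2008.

\bibitem[Iri19]{Iri} H. Iritani. Global mirrors and discrepant transformations for toric Deligne--Mumford stacks. arXiv:1906.00801.

\bibitem[Isi13]{Isi} M. U. Isik. Equivalence of the derived category of a variety with a singularity category. \emph{Int. Math. Res. Not.} (2013), 2787--2808.

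\bibitem[Jou73]{Jou} J.-P. Jouanolou. Une suite exacte de Mayer--Vietoris en $K$-th\'eorie alg\'ebrique. In \emph{Lecture Notes in Math.} 341 (1973), 293--316.

\bibitem[Kap88]{Kap} M. Kapranov. On the derived categories of coherent sheaves on some homogeneous spaces. \emph{Invent. Math.} 92 (1988), 479--508.

\bibitem[Kaw06]{Kaw} Y. Kawamata. Derived categories of toric varieties. \emph{Michigan Math. J.} 54 (2006), 517--535.

\bibitem[KV95]{KV} A. Knapp and D. Vogan. \emph{Cohomological Induction and Unitary Representations}. Princeton Univ. Press, 1995.

\bibitem[Kuz11]{Kuz} A. Kuznetsov. Base change for semiorthogonal decompositions. \emph{Compos. Math.} 147 (2011), 852--876.

\bibitem[NS09]{NS} N. Nekrasov and S. Shatashvili. Supersymmetric vacua and Bethe ansatz. arXiv:0901.4744.

\bibitem[Pre11]{Pre} A. Preygel. Thom--Sebastiani and duality for matrix factorizations. arXiv:1101.5834.

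\bibitem[Sal87]{Sal} M. Salvetti. Topology of the complement of real hyperplanes in $\C^N$. \emph{Invent. Math.} 88 (1987), 603--618.

\bibitem[Seg11]{Seg} E. Segal. Equivalences between GIT quotients of Landau--Ginzburg B-models. \emph{Comm. Math. Phys.} 304 (2011), 411--432.

\bibitem[Sei08]{Sei} P. Seidel. \emph{Fukaya Categories and Picard--Lefschetz Theory}. Eur. Math. Soc., 2008.

\bibitem[Shi12]{Shi} I. Shipman. A geometric approach to Orlov's theorem. \emph{Compos. Math.} 148 (2012), 1365--1389.

\bibitem[SV17]{SV} \v{S}. \v{S}penko and M. Van den Bergh. Non-commutative resolutions of quotient singularities for reductive groups. \emph{Invent. Math.} 210 (2017), 3--67.

\bibitem[Tho97]{Tho} R. W. Thomason. The classification of triangulated subcategories. \emph{Compos. Math.} 105 (1997), 1--27.

\bibitem[Ver76]{Ver} J.-L. Verdier. Stratifications de Whitney et th\'eor\`eme de Bertini--Sard. \emph{Invent. Math.} 36 (1976), 295--312.

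\bibitem[ZZ26]{ZZ} N. Zhang and S. Zhang. Counterexamples to the inequality part of the DK conjecture in every dimension at least three. arXiv:2612.01502.

\end{thebibliography}
\end{document}
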